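# ABELIAN VARIETIES WITH SESHADRI CONSTANT LESS THAN TWO

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all polarized complex abelian varieties, of any dimension and type, whose Seshadri constant is less than 2. They are those which have, as a polarized direct factor, an elliptic curve of degree one, a hyperelliptic Jacobian or the Jacobian of a plane quartic. For principal polarizations this proves a conjecture of Debarre. The main step is to sum over the fibres of the Gauss map of the theta divisor.

## Contents

1. Introduction
2. Three families of Jacobians and the classification theorem
3. Second order theta functions and sums over the fibres of the Gauss map
4. Small curves on Jacobians and on arbitrary polarized abelian varieties
5. Comparison to earlier results and some consequences

## 1. Introduction

The Seshadri constant of an ample line bundle $L$ on a complex abelian variety $B$ measures how singular a curve of given degree can be. It is defined by

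$$\varepsilon(B,L)=\inf_Z \frac{L\cdot Z}{\operatorname{mult}_0 Z},$$

where $Z$ runs through the irreducible curves containing the origin. Its exact value is rarely known, but small values are expected to occur only for simple geometric reasons.

Nakamaye [N] showed that $\varepsilon(B,L)\ge 1$, with equality exactly when an elliptic curve of degree one splits off. For the next values Debarre [D] made the following conjecture: *an indecomposable principally polarized abelian variety of dimension $g\ge4$ with Seshadri constant less than $2$ is the Jacobian of a hyperelliptic curve.* He related this to the $\Gamma_{00}$ conjecture of van Geemen and van der Geer [G-G] on the Schottky problem.

In this paper we prove Debarre's conjecture, and we extend it to polarizations of arbitrary type. As a consequence, the Seshadri constants of polarized abelian varieties which are less than 2 are exactly the numbers

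$$1,\quad \tfrac43,\quad \tfrac32,\quad \tfrac85,\quad\dots,\quad \tfrac{2g}{g+1},\quad\dots$$

In section 2 we recall the known examples and state the classification. In section 3 we show that an indecomposable principal polarization with Seshadri constant less than 2 comes from a Jacobian. This is the main part of the proof, and it uses Krichever's theorem on tangent trisecants. In section 4 we decide which Jacobians occur, and we reduce arbitrary polarizations to principal ones by gluing along finite symplectic modules. In §5 we compare the result and the method with earlier work.

**Notation.** All varieties are defined over $\mathbb C$. A polarized abelian variety is *indecomposable* if it is not the product of two nonzero polarized abelian varieties.

We write $(A,\Theta)$ for a principally polarized abelian variety of dimension $g$, and $V$ for its tangent space at $0$. We take for $\Theta$ the divisor of the Riemann theta function $\theta$ on $V$. Derivatives along vectors $u,w\in V$ are written $\theta_u,\theta_{uw}$, and $d\theta(x)\in V^*$ is the differential at $x$. We use the same letter for a point of $A$ and for a lift of it to $V$. Finally, $\mathbb P$ is the projective space of lines in $V^*$.

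## 2. Three families of Jacobians and the classification theorem

Table 1 lists three families of Jacobians, with their canonical polarizations and their Seshadri constants. The first entry is obvious. The others are due to Steffens [S] in genus 2, to Bauer and Szemberg [B-S] in genus 3, and to Debarre [D] in higher genus.

Table 1: Jacobians with Seshadri constant less than 2

| curve | genus | $\varepsilon$ |
|---|---|---|
| elliptic | $1$ | $1$ |
| hyperelliptic | $g\ge2$ | $2g/(g+1)$ |
| smooth plane quartic | $3$ | $12/7$ |

We call an irreducible curve $Z\subset B$ through $0$ *small* if

$$L\cdot Z<2\operatorname{mult}_0Z .$$

Thus $\varepsilon(B,L)<2$ if and only if $B$ contains a small curve.

Let $f\colon T\to B$ be a nonconstant morphism from a smooth projective curve, of degree $e$ onto its image $Z$. Then $\deg f^*L=e\,L\cdot Z$, and the scheme-theoretic fibre $f^{-1}(0)$ has degree $e\operatorname{mult}_0Z$. Hence

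$$\deg f^*L\ \ge\ \varepsilon(B,L)\,\deg f^{-1}(0).\tag{1}$$

**Lemma (Products).** *Let $(B,L)=\prod_i(B_i,L_i)$. Then $\varepsilon(B,L)=\min_i\varepsilon(B_i,L_i)$, and every small curve of $B$ lies in one of the factors.*

*Proof.* Let $f=(f_i)$ be the normalization of a curve $Z$ through $0$. Then $L\cdot Z=\sum_i\deg f_i^*L_i$. We have $f^{-1}(0)\subset f_i^{-1}(0)$, so by (1) each nonconstant $f_i$ contributes at least $\varepsilon(B_i,L_i)\operatorname{mult}_0Z$ to this sum. This gives $\varepsilon(B,L)\ge\min_i\varepsilon(B_i,L_i)$, and the reverse inequality is clear.

Since all $\varepsilon(B_i,L_i)\ge1$ by [N], only one $f_i$ can be nonconstant if $Z$ is small. □

The result of this paper is that Table 1 accounts for all Seshadri constants below 2.

**Theorem (Classification).** *A polarized abelian variety $(B,L)$ satisfies $\varepsilon(B,L)<2$ if and only if*

$$(B,L)\cong(J,\Theta_J)\times(B_0,L_0),$$

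*where $(J,\Theta_J)$ is one of the Jacobians of Table 1 and $B_0$ may be zero. In this case $\varepsilon(B,L)$ is the least of the values which Table 1 assigns to such factors.*

The proof is completed in §4.

## 3. Second order theta functions and sums over the fibres of the Gauss map

In this section $(A,\Theta)$ is indecomposable and $g\ge2$. Then $\Theta$ is irreducible, and its Gauss map

$$\gamma\colon\Theta_{\rm reg}\to\mathbb P,\qquad x\mapsto[d\theta(x)],$$

is dominant, hence generically finite [B-L, §§4.3, 4.4]. Moreover, no nonzero translation preserves $\Theta$.

Let $\Gamma_{00}$ be the space of sections of $\mathcal O(2\Theta)$ which vanish to order at least 4 at the origin. By a *base point* we mean a common zero of these sections.

*Every point of a small curve $Z$ is a base point.* Indeed, if the divisor of a section in $\Gamma_{00}$ does not contain $Z$, then intersecting it with $Z$ gives $2\,\Theta\cdot Z\ge4\operatorname{mult}_0Z$.

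We recall how a base point gives rise to a quadric. Let $\kappa=(\kappa_\sigma)$ be the vector of the $2^g$ standard theta functions of second order. They are even, they form a basis of $H^0(A,\mathcal O(2\Theta))$, and they satisfy Riemann's addition formula

$$\theta(x+a)\,\theta(x-a)=\sum_\sigma\kappa_\sigma(x)\,\kappa_\sigma(a).$$

By evenness, $\Gamma_{00}$ is defined by the vanishing at $0$ of the value and of the second derivatives. Hence $a$ is a base point if and only if $\kappa(a)$ is a linear combination of $\kappa(0)$ and the vectors $\kappa_{uw}(0)$.

Differentiating the addition formula twice at $a=0$ gives

$$\sum_\sigma\kappa_\sigma(x)\,(\kappa_\sigma)_{uw}(0)=2\,(\theta\,\theta_{uw}-\theta_u\theta_w)(x).$$

For a base point $a$ we therefore have an identity

$$\theta(x+a)\,\theta(x-a)=c\,\theta(x)^2+\theta(x)\,\big(q_a(\partial)\theta\big)(x)-q_a(d\theta(x)).\tag{2}$$

Here $c\in\mathbb C$ and $q_a\in\operatorname{Sym}^2V$. We view $q_a$ both as a differential operator on $V$ and as a quadratic form on $V^*$. In particular,

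$$\theta(x+a)\,\theta(x-a)=-\,q_a(d\theta(x))\qquad(x\in\Theta).\tag{3}$$

Since $\gamma$ is dominant, (3) determines $q_a$, and $q_a$ depends linearly on $\kappa(a)$. Thus, on the set of base points, $a\mapsto q_a$ is an algebraic section of $\operatorname{Sym}^2V\otimes\mathcal O(2\Theta)$.

If $a\ne0$ in $A$, then neither factor on the left of (3) vanishes identically on the irreducible variety $\Theta$, and so $q_a\neq0$. We call the rank of $q_a$ the *rank* of the base point $a$.

The case of low rank is known.

**Theorem** [K], [G]. *If there is a base point $a\ne0$ of rank at most $2$, then $(A,\Theta)$ is the Jacobian of a smooth curve.*

The precise statement which we quote from [K], and Grushevsky's reduction to it, are given in the appendix below. We now treat the remaining case.

**Theorem (Base points of higher rank).** *There is no irreducible curve $Z\subset A$ all of whose nonzero points are base points of rank at least $3$.*

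*Proof.* Suppose that $Z$ is such a curve. Let $\nu\colon T\to Z$ be its normalization, put $T^\circ=T\setminus\nu^{-1}(0)$, and write $q_t$ for $q_{\nu(t)}$. Consider the hypersurface

$$Q=\{(t,\xi)\in T^\circ\times\mathbb P\mid q_t(\xi)=0\}.$$

A quadric of rank at least 3 is reduced, irreducible and rational, and it lies in no hyperplane. Hence $Q$ is a reduced and irreducible variety of dimension $g-1$.

*Step 1. An incidence matrix.* Choose a nonempty Zariski open set $\mathbb P^\circ\subset\mathbb P$ over which both $\gamma$ and the projection $Q\to\mathbb P$ are finite and étale. Let $\Theta^\circ$ and $Q^\circ$ be the inverse images of $\mathbb P^\circ$. If $Q\to\mathbb P$ is not dominant, then $Q^\circ$ is empty; we allow this.

For $x\in\Theta^\circ$, let $D_x$ be the divisor on $T$ of the section $t\mapsto\theta(x+\nu(t))$. By (3) this section is not identically zero. Also by (3), the part of $D_x$ lying in $T^\circ$ is bounded by the divisor of $t\mapsto q_t(\gamma(x))$ on $T^\circ$. The latter is the fibre of $Q^\circ$ over $\gamma(x)$, and it is reduced.

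After shrinking $\mathbb P^\circ$ we may assume two further properties.

(a) The part $D_0$ of $D_x$ supported on the finite set $\nu^{-1}(0)$ does not depend on $x\in\Theta^\circ$.

(b) The closed subset

$$I=\{(x,(t,\xi))\in\Theta^\circ\times_{\mathbb P^\circ}Q^\circ\mid x+\nu(t)\in\Theta\}$$

is a union of connected components of the finite étale cover $\Theta^\circ\times_{\mathbb P^\circ}Q^\circ$ of $\mathbb P^\circ$.

For (a), note that the multiplicity of $D_x$ at a given point of $T$ is constant on a dense Zariski open subset of $\Theta$. For (b), remove the images of those components of $I$ which do not dominate $\mathbb P^\circ$.

Let $\Omega\subset\mathbb P^\circ$ be a small ball. Over $\Omega$, the sheets of $\Theta^\circ$ and $Q^\circ$ are given by holomorphic maps

$$x_1,\dots,x_r\colon\Omega\to\Theta,\qquad t_1,\dots,t_s\colon\Omega\to T^\circ .$$

Put $m_{ij}=1$ if $x_i+\nu(t_j)\in\Theta$, and $m_{ij}=0$ otherwise. By (b) the matrix $M=(m_{ij})$ is constant on $\Omega$, and we have

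$$D_{x_i}=D_0+\sum_j m_{ij}\,[t_j].\tag{4}$$

We shall show that the row sums of this incidence relation must move, whereas its column sums cannot.

*Step 2. The sums along rows.* For a divisor $D=\sum n_p[p]$ on $T$ put $S(D)=\sum n_p\,\nu(p)\in A$. This point depends only on the linear equivalence class of $D$. In degree zero, $S$ is the homomorphism $\nu_*\colon\operatorname{Pic}^0(T)\to A$.

Let $\varphi\colon A\to\operatorname{Pic}^0(A)$ be the isomorphism given by the polarization. The class of $D_x$ is $\nu^*\mathcal O(\Theta)\otimes\nu^*\varphi(x)$. Hence

$$S(D_x)=\alpha(x)+\text{const},\qquad\alpha=\nu_*\circ\nu^*\circ\varphi .$$

Up to sign, $\alpha$ is Matsusaka's endomorphism attached to $Z$ and $\Theta$. Its trace on $H_1(A,\mathbb Z)$ is $\pm2\,\Theta\cdot Z$ ([M]; see also [B-L, §11.6]). In particular $\alpha\ne0$.

We also write $\alpha$ for the induced linear map of $V$. Consider the $V$-valued 1-forms $dx_i$ and $\omega_j=d(\nu\circ t_j)$ on $\Omega$. Applying $S$ to (4) and differentiating, we obtain

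$$\alpha\,dx_i=\sum_j m_{ij}\,\omega_j\qquad(1\le i\le r).\tag{5}$$

*Step 3. The sums along columns.* We claim that

$$\sum_i m_{ij}\,dx_i=0\qquad(1\le j\le s).\tag{6}$$

There is nothing to prove if $Q^\circ$ is empty. Otherwise we sum over the fibres of the finite étale map $I\to Q^\circ$ and obtain a morphism

$$\beta\colon Q^\circ\to A,\qquad\beta(t,\xi)=\sum_{\substack{x\in\gamma^{-1}(\xi)\\ x+\nu(t)\in\Theta}}x .$$

Each nonempty fibre of $Q^\circ\to T^\circ$ is an open subset of an irreducible rational variety. A morphism from such a set to an abelian variety is constant. Hence $\beta$ descends to a rational map on $T$, that is, to a morphism $b\colon T\to A$. On $\Omega$ we thus have

$$b(t_j(\xi))=\sum_i m_{ij}\,x_i(\xi).\tag{7}$$

The map $x_i$ takes its values in $\Theta$, and the tangent space of $\Theta$ at $x_i(\xi)$ is $\ker\xi$. So, at the point $\xi$, *all* the forms $dx_i$ take their values in the same hyperplane $\ker\xi$. Differentiating (7), with a local coordinate on $T$, we find

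$$\xi\big(b'(t_j(\xi))\big)\,dt_j=0 .$$

The form $dt_j$ is not identically zero, since an open subset of $Q^\circ$ cannot lie in one fibre of $Q\to T^\circ$. Therefore the algebraic condition $\xi(b'(t))=0$ holds on a nonempty Euclidean open subset of the irreducible variety $Q$, and hence on all of $Q$.

For fixed $t$ the quadric $q_t(\xi)=0$ lies in no hyperplane. It follows that $b'(t)=0$. Thus $b$ is constant, and (7) gives (6).

*Step 4. Positivity.* Apply $\alpha$ to (6) and insert (5). For the column $\omega=(\omega_j)$ this gives

$$M^{t}M\,\omega=0 .$$

Since $M$ is a real matrix, $M^tM$ and $M$ have the same kernel on complex vectors. Applying this to each coordinate of $\omega$, we obtain $M\omega=0$. By (5) this means $\alpha\,dx_i=0$ for all $i$. (If $s=0$, this is already the content of (5).)

Now $x_1$ is a local inverse of $\gamma$, so the image of $dx_1$ at $\xi$ is the whole hyperplane $\ker\xi$. Hence $\alpha$ vanishes on $\ker\xi$ for every $\xi\in\Omega$. These hyperplanes span $V$, and so $\alpha=0$. This contradicts Step 2. □

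Since a small curve consists of base points, the two theorems together give the following.

**Theorem (Reduction to Jacobians).** *If an indecomposable principally polarized abelian variety of dimension at least $2$ contains a curve of base points, then it is a Jacobian. In particular, this holds if its Seshadri constant is less than $2$.*

**Appendix.** We use the following form of Krichever's theorem. It is condition (C) in his characterization of Jacobians by tangent trisecants [K].

*Let $(A,\Theta)$ be indecomposable, let $a\ne0$ in $A$ and $w\neq0$ in $V$, and put $P(x)=\theta(x+a)\theta(x-a)$. If*

$$P_w\,\theta_w=P\,\theta_{ww}\quad\text{on }\Theta,$$

*then $(A,\Theta)$ is the Jacobian of a smooth curve.*

The deduction of the theorem on base points of rank at most 2 is due to Grushevsky [G]. A nonzero quadratic form of rank at most 2 factors as $q_a=uw$ with nonzero $u,w\in V$. Then (2) reads

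$$P=c\,\theta^2+\theta\,\theta_{uw}-\theta_u\theta_w .$$

On $\Theta$ this gives $P=-\theta_u\theta_w$. Differentiating along $w$ first and then restricting to $\Theta$ gives $P_w=-\theta_u\theta_{ww}$. These two equations imply Krichever's condition. □

## 4. Small curves on Jacobians and on arbitrary polarized abelian varieties

We first determine the small curves on Jacobians of genus at least 4. Computations of this kind occur in [D]. We include a proof in the appendix to this section, because we need to know the curve itself and not only the Seshadri constant.

**Lemma (Small curves on Jacobians).** *Let $C$ be a smooth curve of genus $g\ge4$, and let $Z$ be a small curve on its Jacobian $J$. Then $C$ is hyperelliptic, and*

$$Z=\{p-\iota p\mid p\in C\},$$

*where $\iota$ is the hyperelliptic involution. In particular, $Z$ generates $J$.*

A curve of genus 2 or 3 is hyperelliptic or a plane quartic. Combining the lemma with the reduction to Jacobians, we therefore obtain

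**Theorem (Debarre's conjecture).** *The indecomposable principally polarized abelian varieties with Seshadri constant less than $2$ are exactly those of Table 1.*

We now pass to arbitrary polarizations.

*Proof of the classification theorem.* If $(B,L)$ has a factor from Table 1, then $\varepsilon(B,L)<2$ by the lemma on products.

Conversely, let $Z\subset B$ be a small curve. Let $n=\dim B$, and let $(d_1,\dots,d_n)$ be the type of $L$. Choose a *simple* abelian variety $B'$ of dimension $n+4$ with a polarization $L'$ of type $(1,1,1,1,d_1,\dots,d_n)$. A very general one of this type will do.

The kernels $K(L)$ and $K(L')$ of the two polarizations, with their commutator pairings, are both isomorphic to the standard symplectic module $\bigoplus_i(\mathbb Z/d_i)^2$. Exchanging the two coordinates in each summand inverts the pairing. So there is an isomorphism $K(L)\to K(L')$ which inverts the pairings, and its graph $H$ is a maximal isotropic subgroup of $K(L\boxtimes L')$. Hence $L\boxtimes L'$ descends to a principal polarization $\Theta$ on

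$$A=(B\times B')/H$$

(see [B-L, §6.3]). As $H$ is the graph of an isomorphism, both $B$ and $B'$ embed into $A$. The polarization $\Theta$ restricts to $L$ on $B$, so $Z$ is a small curve of $(A,\Theta)$.

Decompose $(A,\Theta)$ into indecomposable factors. By the lemma on products, $Z$ lies in one of them, say $J$. By the preceding theorem, $J$ is one of the Jacobians of Table 1.

Since $B'$ is simple and $\dim B'>\dim B$, the varieties $B$ and $B'$ have no common isogeny factor. Hence every abelian subvariety of $B\times B'$ is of the form $B_1\times 0$ or $B_1\times B'$ with $B_1\subset B$. Consequently, either $J\subset B$ or $J\supset B'$.

In the second case $\dim J\ge5$, and so $Z$ generates $J$ by the lemma on small curves. Since $Z\subset B$, this gives $B'\subset J\subset B$, which is impossible.

Thus $J\subset B$, and $L$ restricts to a principal polarization on $J$. Let $B_0\subset B$ be the complementary abelian subvariety with respect to $L$. Then $J\cap B_0\subset K(L|_J)=0$. Hence addition is an isomorphism of polarized abelian varieties

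$$(J,L|_J)\times(B_0,L|_{B_0})\cong(B,L).$$

Finally, we continue to split off factors from Table 1 as long as possible. By what we have just proved, the remaining factor is zero or has Seshadri constant at least 2. The lemma on products now gives the value of $\varepsilon(B,L)$. □

**Appendix.**

*Proof of the lemma on small curves.* By a theorem of Welters [W], the set of base points on $J$ is the surface $C-C$, together with at most two further points if $g=4$. Hence $Z\subset C-C$.

Let $\delta\colon C\times C\to J$ be the map $(p,q)\mapsto p-q$. Let $\Delta$ be the diagonal, and let $F$ be the sum of a fibre of each projection. Then

$$F^2=2,\qquad F\cdot\Delta=2,\qquad\Delta^2=2-2g,\qquad\delta^*\Theta\equiv(g-1)F+\Delta .$$

The scheme-theoretic fibre $\delta^{-1}(0)$ equals $\Delta$, because the Abel–Jacobi map is an embedding.

Choose an irreducible curve $Y\subset C\times C$ which maps onto $Z$. Then $Y\ne\Delta$, and the smallness of $Z$ means that

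$$N\cdot Y<0,\qquad N=\delta^*\Theta-2\Delta\equiv(g-1)F-\Delta .$$

Suppose first that $C$ is hyperelliptic. The graph $G$ of $\iota$ has class $2F-\Delta$, and so $N\equiv(g-3)F+G$. Since $F$ is ample, $N\cdot Y<0$ forces $Y=G$. Now $p-\iota p=2p-h$, where $h$ is the hyperelliptic class. So $Z$ is a translate of the image of an Abel–Jacobi curve under multiplication by 2, and it generates $J$.

Suppose now that $C$ is not hyperelliptic, and embed it canonically. The symmetric bilinear form of a quadric containing $C$ gives a symmetric section of $K_C\boxtimes K_C$ which vanishes on $\Delta$. By symmetry it vanishes there to order at least 2. It is thus a section of $(K_C\boxtimes K_C)(-2\Delta)$, whose class is $2N$.

Since $N\cdot Y<0$, all these sections vanish on $Y$. This means that, for $(p,q)\in Y\setminus\Delta$, the chord through $p$ and $q$ lies on every quadric containing $C$. There are infinitely many such chords.

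By the Enriques–Babbage theorem [A-C-G-H, Chap. III, §3], the intersection of these quadrics is one of the following:

- the curve $C$ itself;
- a Veronese surface;
- for trigonal $C$, a rational normal scroll, which for $g=4$ is a quadric surface, possibly a cone.

The first two contain no lines. In the third case every line, with at most one exception, is spanned by a divisor of a $g^1_3$. There are at most two such pencils. Hence, for one map $\pi\colon C\to\mathbb P^1$ of degree 3, the curve $Y$ is a component of

$$R=\overline{\{(p,q)\mid p\ne q,\ \pi(p)=\pi(q)\}}\equiv3F-\Delta .$$

We compute $N\cdot R=2g-8\ge0$. If $R$ is irreducible, this contradicts $N\cdot Y<0$.

If $R$ is reducible, then $\pi$ is a cyclic cover, and $R$ consists of the graphs of an automorphism of order 3 and of its inverse. The map $(p,q)\mapsto(q,p)$ exchanges these two graphs and preserves $N$. So each has intersection number $g-4\ge0$ with $N$, which is again a contradiction. □

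## 5. Comparison to earlier results and some consequences

We begin with the method. The use of $\Gamma_{00}$ for bounding Seshadri constants is taken from [D]. The system itself was introduced in [G-G], where it was conjectured to characterize Jacobians. Its base locus was determined by Welters [W] for Jacobians, and studied by Izadi [I] in dimension 4 and by Beauville and Debarre [B-D] for general abelian varieties. The translation of a base point into the identity (2) is standard in these works.

Grushevsky's result [G] holds in every dimension, but it needs the hypothesis that the rank is at most 2. Section 3 removes this hypothesis for base points which move in a curve, and that is what the Seshadri constant requires. Our argument says nothing about isolated base points.

On a Jacobian one sees where the hypothesis on the rank enters. For $a=p-q$, the quadric $q_a=0$ is the union of the two hyperplanes of canonical divisors through $p$ and through $q$. Step 3, applied to the first of these, shows only that $b'$ is proportional to the tangent vector of the Abel–Jacobi curve at $p$. So $b$ need not be constant.

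Next, we compare the statements. The theorem of [N] describes the value 1, and [S] and [B-S] treat principal polarizations in dimensions 2 and 3. Since $12/7=2\cdot6/(6+1)$, the classification has the following consequences in all dimensions.

**Corollary.** *(1) The Seshadri constants less than $2$ of polarized abelian varieties are exactly the numbers $2g/(g+1)$ with $g\ge1$.*

*(2) An indecomposable polarization which is not principal has Seshadri constant at least $2$. In particular, this holds for every non-principal polarization on a simple abelian variety.*

*(3) An indecomposable polarized abelian variety of dimension $g\ge2$ has Seshadri constant at least $2g/(g+1)$. Equality holds exactly for hyperelliptic Jacobians with their canonical polarization.*

Lower bounds for Seshadri constants also give lower bounds for the degrees of hyperelliptic curves; this connection is studied by Alvarado [Al]. In our situation it gives the following.

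**Corollary.** *Suppose that $(B,L)$ has no factor from Table 1. Then every nonconstant morphism $f\colon C\to B$ from a hyperelliptic curve of genus $h$ satisfies $\deg f^*L\ge h+1$.*

*Proof.* Translate $f$ so that one Weierstrass point maps to $0$. Then $2f$ maps all $2h+2$ Weierstrass points to $0$. Inequality (1), applied to $2f$, gives $4\deg f^*L\ge2(2h+2)$. □

Finally, the strict inequality in the classification theorem is needed. Apply the gluing of §4 to an elliptic curve with a polarization of degree 2 and to a simple abelian variety of dimension at least 2 and type $(1,\dots,1,2)$. The result is an indecomposable principally polarized abelian variety containing a smooth curve of degree 2. In large dimension these varieties depend on more parameters than Jacobians do, so a general one has Seshadri constant exactly 2. We do not classify the polarized abelian varieties with $\varepsilon=2$.
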